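\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conclusion}[theorem]{Conclusion}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\conc}{{}^\frown\!}
\newcommand{\lh}{{\rm lh}}
\newcommand{\rest}{{\restriction}}
\newcommand{\vtl}{\vartriangleleft}
\newcommand{\dom}{{\rm dom}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\forces}{\Vdash}
\newcommand{\bV}{{\bf V}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\cM}{{\mathcal M}_\lambda}
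\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gd}{{\mathfrak d}}
\newcommand{\add}{{\rm add}}
\newcommand{\cov}{{\rm cov}}
\newcommand{\non}{{\rm non}}
\newcommand{\cof}{{\rm cof}}

\begin{document}

\title{The higher Cicho\'n diagram at successor cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\lambda=\lambda^{<\lambda}$ be a successor cardinal, for instance
$\aleph_1$ under CH. We show that a $({<}\lambda)$--complete $\lambda^+$--cc
forcing can give arbitrary regular values above $\lambda$ to
$\gb_\lambda\leq\non(\cM)\leq\cov(\cM)\leq\gd_\lambda$. No large cardinals
are needed. On the other hand, $\add(\cM)=\gb_\lambda$ and
$\cof(\cM)=\gd_\lambda$ hold for every such $\lambda$.
\end{abstract}

\maketitle

\section{Introduction}
For an uncountable regular $\lambda$, the possible values of the bounding
number $\gb_\lambda$ and the dominating number $\gd_\lambda$ were determined
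by Cummings and Shelah \cite{CuSh95}. Their relations to the ideal $\cM$ of
meagre subsets of ${}^\lambda2$ are less well understood. As in the
countable case, we have
\[\add(\cM)\leq\gb_\lambda\leq\non(\cM)\qquad\mbox{and}\qquad
\cov(\cM)\leq\gd_\lambda\leq\cof(\cM),\]
see Brendle, Brooke-Taylor, Friedman and Montoya \cite{BBFM}. If
$\lambda^{<\lambda}>\lambda$, then the ideal behaves in a degenerate way and
strict inequalities are available (Landver \cite{La92}, Blass, Hyttinen and
Zhang \cite{BHZ}, Brendle \cite{Br22}). Under the usual assumption
$\lambda^{<\lambda}=\lambda$, making any one of these four inequalities
strict is known as the problem of {\em horizontal separation}. Shelah
\cite{Sh945}, answering a question of Matet, obtained
$\cov(\cM)<\gd_\lambda$ starting with a supercompact $\lambda$. The survey of
van der Vlugt \cite{vdV25} records this as the only known separation, and we
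are not aware of any at a cardinal that is not inaccessible. Successor
cardinals present a particular obstacle. By Hyttinen \cite{Hy06} and Matet
and Shelah \cite{MaSh}, for a successor $\lambda=\lambda^{<\lambda}$ the two
characteristics defined by eventually different functions are equal to
$\gb_\lambda$ and $\gd_\lambda$. So the standard way of making the ground
model meagre cannot separate anything there.

Here we decide all four inequalities for every successor
$\lambda=\lambda^{<\lambda}$. Two of them can be strict, even simultaneously.
Whenever $\lambda<\theta_1\leq\theta_2\leq\theta_3\leq\theta_4$ are regular
and $\theta_4\leq\theta_5=\theta_5^\lambda$, some $({<}\lambda)$--complete
$\lambda^+$--cc forcing notion forces
\[\gb_\lambda=\theta_1,\quad \non(\cM)=\theta_2,\quad \cov(\cM)=\theta_3,
\quad \gd_\lambda=\theta_4,\quad 2^\lambda=\theta_5\]
(Conclusion \ref{values}). This holds for every uncountable
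$\lambda=\lambda^{<\lambda}$ that is not strongly inaccessible. In
particular, CH is consistent with
\[\aleph_2<\gb_{\aleph_1}<\non({\mathcal M}_{\aleph_1})<
\cov({\mathcal M}_{\aleph_1})<\gd_{\aleph_1}<2^{\aleph_1},\]
relative to ZFC alone. The other two inequalities are never strict at a
successor $\lambda=\lambda^{<\lambda}$ (Theorem \ref{zfc}).

The method resembles the proof of the iteration theorem for semi--purely
proper forcing in Ros{\l}anowski and Shelah \cite[2.5--2.7]{RoSh942}. At each
stage of that proof one prepares a coherent system of fewer than $\lambda$
conditions, indexed by the possible initial segments of the generic. The
members are improved in turn, with no appeal to pure decidability, and in the
end any given condition can be extended so as to lie purely above one of
them. Our construction differs in two ways. First, our systems agree on a
sub-iteration rather than on initial segments of the iteration. Second, in
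\cite{RoSh942} the inaccessibility of $\lambda$ keeps all the systems small,
whereas we exploit the first stage at which the system grows to size
$\lambda$. At that stage no single condition of the sub-iteration can be in
conflict with all of its members. The iteration theorem of \cite{RoSh942}
itself is not used.

Several ingredients are borrowed. Our iterands are versions of the
almost disjoint forcing of Jensen and Solovay \cite{JeSo70}. Splitting a new
branch into too many pieces goes back to Silver \cite{Si71}, and splitting
conditions with a common projection inside an iteration goes back to Laver
and Shelah \cite{LaSh81}. Comparing an iteration with its sub-iterations is
the plan of Blass and Shelah \cite{BlSh89} and of \cite{Sh945}, and iterating
along a directed set is due to Hechler \cite{He74} (see also \cite{CuSh95}).
The diagonal choice in Lemma \ref{run} is a form of a device of
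Bartoszy\'nski \cite{Ba87}.

The rest of the Introduction fixes notation and quotes standard facts. The
preservation theorem is proved in the second section, and the models are
constructed in the third. The fourth section contains the ZFC results.

\subsection{Notation}
As in \cite{RoSh942}, $p\leq q$ means that $q$ is the stronger condition.

\begin{enumerate}
\item Throughout, $\lambda$ is an uncountable cardinal with
$\lambda^{<\lambda}=\lambda$, so it is regular. {\bf In Sections 2 and 3,
$\lambda$ is not strongly inaccessible}, and $\mu<\lambda$ is the least
cardinal with $2^\mu=\lambda$. Then $\mu$ is infinite and, by the regularity
of $\lambda$, the set ${}^{<\mu}2$ has size less than $\lambda$.
\item For sequences, $s\vtl t$ says that $s$ is a proper initial segment of
$t$, and $\lh(s)$ is the length of $s$.
\item The topology of ${}^\lambda2$ is generated by the sets
$[s]=\{x\in{}^\lambda2:s\vtl x\}$ for $s\in{}^{<\lambda}2$. A set is {\em
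meagre\/} if it is a union of $\lambda$ nowhere dense sets. A union of fewer
than $\lambda$ nowhere dense sets is nowhere dense.
\item For $f,g\in{}^\lambda\lambda$, $g$ {\em dominates\/} $f$ if
$f(\alpha)\leq g(\alpha)$ for all large $\alpha$. For a directed order $S$
with no greatest element, $\gb(S)$ is the least size of an unbounded subset
and $\gd(S)$ is the least size of a cofinal subset. The numbers
$\gb_\lambda,\gd_\lambda$ are those of the domination order.
\end{enumerate}

\subsection{Background on the diagram and on subforcings}
We use the following equalities, valid for all regular
$\lambda=\lambda^{<\lambda}$ (see \cite{Br22} or \cite[Section 2]{vdV25}):
\begin{equation}
\label{truss}
\add(\cM)=\min\{\gb_\lambda,\cov(\cM)\},\qquad
\cof(\cM)=\max\{\gd_\lambda,\non(\cM)\}.
\end{equation}

\begin{definition}
Let $\bbP$ be a suborder of a forcing notion $\bbQ$.
\begin{enumerate}
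\item A condition $p\in\bbP$ is a {\em reduction\/} of $q\in\bbQ$ if every
$r\in\bbP$ with $r\geq p$ is compatible with $q$ in $\bbQ$.
\item We write $\bbP\lessdot\bbQ$ if conditions incompatible in $\bbP$ are
incompatible in $\bbQ$, and every member of $\bbQ$ has a reduction in $\bbP$.
\item A {\em canonical $\bbP$--name\/} for a member of ${}^\lambda\lambda$
(of ${}^\lambda2$) is a sequence $\langle(W_\alpha,v_\alpha):
\alpha<\lambda\rangle$, where $W_\alpha$ is a maximal antichain of $\bbP$ and
$v_\alpha$ maps $W_\alpha$ into $\lambda$ (into $2$). It is interpreted in
the obvious way. For $x\in\bV$, the canonical name $\check x$ has every
$W_\alpha$ equal to the singleton of the weakest condition.
\end{enumerate}
\end{definition}

Suppose that $\bbP\lessdot\bbQ$. Then canonical $\bbP$--names are canonical
$\bbQ$--names with the same interpretation. If $G\subseteq\bbP$ is generic,
then $\bbQ/G$ consists of the members of $\bbQ$ compatible with all members
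of $G$. A filter generic for $\bbQ/G$ over $\bV[G]$ is generic for $\bbQ$
over $\bV$ and includes $G$. A condition $p\in\bbP$ forces that $q$ is in the
quotient if and only if $p$ is a reduction of $q$.

\section{Synchronized systems and iterations}
Our iterations have two kinds of coordinates. One kind adds a function
dominating a part of the previous extension, and the other makes a part of
the previous extension meagre. We show that coordinates of the second kind
may be cut off from some of their past and still give a complete subforcing.

\begin{definition}
\label{scheme}
A {\em memory scheme\/} consists of an ordinal $\gamma$, a partition of
$\gamma$ into sets $D$ and $B$, and sets $m(\eta)\subseteq\eta$ for
$\eta<\gamma$. A set $J\subseteq\gamma$ is called
\begin{itemize}
\item {\em admissible\/} if $m(\eta)\subseteq J$ for all $\eta\in J\cap D$,
\item {\em closed\/} if $m(\eta)\subseteq J$ for all $\eta\in J$.
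\end{itemize}
We require that $m(\eta)$ is admissible for $\eta\in D$ and closed for
$\eta\in B$.

For $\eta\in D$ let $X_\eta=\lambda\times\lambda$ and
$Z_\eta={}^\lambda\lambda$, and say that $z\in Z_\eta$ {\em forbids\/}
$(\alpha,\beta)\in X_\eta$ if $\beta\leq z(\alpha)$. For $\eta\in B$ let
$X_\eta={}^{<\lambda}2$ and $Z_\eta={}^\lambda2$, and say that $z\in Z_\eta$
{\em forbids\/} $s\in X_\eta$ if $s\vtl z$.
\end{definition}

Fix a memory scheme. Ordinals $\xi\leq\gamma$ are closed, closed sets are
admissible, and intersections of admissible sets are admissible.

By induction on $\xi\leq\gamma$ we define the forcing notions $\bbP_J$ for
admissible $J\subseteq\xi$, and prove \ref{basic}--\ref{main} for them. So,
until the end of the proof of Theorem \ref{main}, $\xi$ is fixed,
$J\subseteq I$ are admissible subsets of $\xi$, and these results are assumed
for subsets of every $\eta<\xi$. In particular:
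\begin{enumerate}
\item[$(\circledast)$] if $\eta<\xi$ and $J'\subseteq I'\subseteq\eta$ are
admissible, then $\bbP_{J'}\lessdot\bbP_{I'}$.
\end{enumerate}

\begin{definition}
\label{forcing}
{\bf A condition} in $\bbP_J$ is a triple $p=(c^p,a^p,F^p)$ of sets of size
less than $\lambda$ such that
\begin{enumerate}
\item[(a)] $c^p$ is a partial function from $J\times\lambda$ to $\lambda$,
\item[(b)] $a^p$, the {\em stem}, consists of pairs $(\eta,s)$ with
$\eta\in J$ and $s\in X_\eta$,
\item[(c)] $F^p$, the set of {\em promises}, consists of pairs
$(\eta,\dot z)$ where $\eta\in J$ and $\dot z$ is a canonical
$\bbP_{J\cap m(\eta)}$--name for a member of $Z_\eta$.
\end{enumerate}
Inclusions and unions of conditions are taken componentwise. For a closed set
$K$, the condition $p\rest K\in\bbP_{J\cap K}$ is obtained by deleting from
$p$ everything at coordinates outside $K$.

\noindent{\bf The order} is given by: $p\leq q$ if and only if $p\subseteq q$
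and
\[q\rest\eta\forces_{\bbP_{J\cap\eta}}\mbox{``$\dot z$ does not forbid $s$''}
\quad\mbox{whenever }(\eta,\dot z)\in F^p\mbox{ and }
(\eta,s)\in a^q\setminus a^p.\]
(By $(\circledast)$, $\dot z$ is a $\bbP_{J\cap\eta}$--name.) We write
$p\leq_\pr q$, and call $q$ a {\em pure\/} extension of $p$, if
$p\subseteq q$ and the two stems agree at every coordinate at which $p$ has a
promise. This implies $p\leq q$.
\end{definition}

\begin{observation}
\label{basic}
\begin{enumerate}
\item $\bbP_J$ is a partial order, and $p\leq q$ implies
$p\rest\eta\leq q\rest\eta$ for every ordinal $\eta$. The union of an
increasing sequence of length less than $\lambda$ is an upper bound for it.
\item $\bbP_J$ is a suborder of $\bbP_I$.
\item If $K$ is closed, $q\in\bbP_I$ and $q\rest K\leq r\in\bbP_{I\cap K}$,
then $r\cup q\in\bbP_I$, $r\leq_\pr r\cup q$ and $q\leq r\cup q$.
\item $\bbP_J$ satisfies the $\lambda^+$--cc.
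\end{enumerate}
\end{observation}

\begin{proof}
(1) The statement about restrictions is immediate. Let $p\leq q\leq r$,
$(\eta,\dot z)\in F^p$ and $(\eta,s)\in a^r\setminus a^p$. If
$(\eta,s)\in a^q$, use $p\leq q$ and $q\rest\eta\leq r\rest\eta$; otherwise
use $q\leq r$. This gives transitivity. Now let $p$ be the union of an
increasing sequence $\langle p_i\rangle_i$. Each
$(\eta,s)\in a^p\setminus a^{p_i}$ is in the stem of some $p_j$ with $j>i$,
and $p_j\rest\eta\leq p\rest\eta$ by the inductive hypothesis. So
$p_i\leq p$.

(2) By $(\circledast)$, $\bbP_{J\cap m(\eta)}\lessdot\bbP_{I\cap m(\eta)}$
and $\bbP_{J\cap\eta}\lessdot\bbP_{I\cap\eta}$ for $\eta\in J$.

(3) The stems of $r$ and $r\cup q$ agree on $K$, so $r\leq_\pr r\cup q$. If
$(\eta,\dot z)\in F^q$ and $(\eta,s)\in a^r\setminus a^q$, then $\eta\in K$.
Hence $r\rest\eta$ forces that $\dot z$ does not forbid $s$, first in
$\bbP_{I\cap K\cap\eta}$ and then, by $(\circledast)$, in
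$\bbP_{I\cap\eta}$. Finally, $r\rest\eta\leq_\pr(r\cup q)\rest\eta$.

(4) By $\lambda^{<\lambda}=\lambda$ and the $\Delta$--system lemma, among any
$\lambda^+$ conditions there are two whose first two components agree at
every coordinate used by both. Their union is a pure extension of each.
\end{proof}

\begin{definition}
\label{systems}
\begin{enumerate}
\item The {\em trace\/} $\tr_J(q)\in\bbP_J$ of $q\in\bbP_I$ consists of the
parts of $c^q$ and $a^q$ at coordinates in $J$, together with those
$(\eta,\dot z)\in F^q$ for which $\eta\in J$ and $\dot z$ is a canonical
$\bbP_{J\cap m(\eta)}$--name.
\item A {\em $(J,I)$--system\/} is a family
$\bar q=\langle q_y:y\in Y\rangle\subseteq\bbP_I$ with $0<|Y|<\lambda$, all
of whose members have the same trace. This trace is denoted by $\tr(\bar q)$.
For systems with the same index set, $\bar q\leq\bar q'$ means that
$q_y\leq q'_y$ for all $y$ and $\tr(\bar q)\leq\tr(\bar q')$.
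\item The pair $(J,I)$ is {\em good\/} if
\begin{enumerate}
\item[$(\alpha)$] $\bbP_J\lessdot\bbP_I$,
\item[$(\beta)$] for every $(J,I)$--system $\bar q$ there is
$p^*\geq\tr(\bar q)$ in $\bbP_J$ which is a reduction of every $q_y$,
\item[$(\gamma)$] if $q\in\bbP_I$ and $p^*\geq\tr_J(q)$ is a reduction of
$q$, then $p^*\geq p$ for every $p\in\bbP_J$ with $p\leq q$.
\end{enumerate}
\end{enumerate}
\end{definition}

Thus $\tr_J(q)$ is the $\subseteq$--largest part of $q$ that belongs to
$\bbP_J$. Traces commute with unions, so an increasing sequence of fewer than
$\lambda$ systems is bounded by the system of its unions. We do not claim
that $q\leq q'$ implies $\tr_J(q)\leq\tr_J(q')$. This is why the traces are
mentioned in the order of systems.

\begin{remark}
The simplest case shows the idea. Let $\lambda=\aleph_1$, $I=\{0,1\}$,
$J=\{1\}\subseteq B$ and $m(1)=\{0\}$. Let $q$ consist of one promise at $1$,
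namely the name for the parity of the Cohen function $c_0$ added at $0$. Let
$p^*$ promise, for each $\sigma\in{}^{<\omega}2$, some ground model branch
through $\sigma$. If $p^*\leq r\in\bbP_J$, then the stem of $r$ is countable
and contains no finite sequence. So some $b\in{}^\omega2$ has no extension in
it. Declaring $c_0\rest\omega=b$ makes $r$ and $q$ compatible, and it leaves
$c_0(\omega)$ free, whatever $r$ may have decided.
\end{remark}

\begin{lemma}
\label{sync}
Assume that $(J,I)$ is good, $0<|Y|<\lambda$, and $p\in\bbP_J$ is a reduction
of $q_y\in\bbP_I$ for each $y\in Y$. Then there is a $(J,I)$--system
$\bar q'$ such that $p\leq\tr(\bar q')$ and $q_y\leq q'_y$ for all $y\in Y$.
\end{lemma}

\begin{proof}
First note:
\begin{enumerate}
\item[$(*)$] if $r\in\bbP_J$ is a reduction of $u\in\bbP_I$, then there are
$u'\geq u,r$ and a reduction $r'$ of $u'$ such that $r'\geq r$ and
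$r'\geq\tr_J(u')$.
\end{enumerate}
Indeed, take any $u'\geq u,r$. Apply $(\beta)$ to the system whose only
member is $u'$ to get $r'$. Then $r'\geq r$ by $(\gamma)$.

We choose $p^n$ and $q^n_y$, increasing with $n<\omega$, so that $p^n$ is a
reduction of every $q^n_y$. Start with $p^0=p$ and $q^0_y=q_y$. Given stage
$n$, go through $Y$ in a well-ordering, building an increasing sequence in
$\bbP_J$ that begins with $p^n$ and taking unions at limits. When $y$ is
reached, the current term $r$ is a reduction of $q^n_y$. Apply $(*)$ to $r$
and $q^n_y$, let $q^{n+1}_y=u'$, and let $r'$ be the next term. The union
$p^{n+1}$ of this sequence is a reduction of every $q^{n+1}_y$, and
\[p^n\subseteq\tr_J(q^{n+1}_y)\subseteq p^{n+1}\qquad\mbox{for all }y\in Y.\]
Hence all the conditions $q'_y=\bigcup_nq^n_y$ have the trace
$\bigcup_np^n$.
\end{proof}

The next lemma is the single step of the construction. A promised branch is
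either separated from a competing one or absorbed into the trace.

\begin{lemma}
\label{step}
Let $\bar q=\langle q_y:y\in Y\rangle$ be a $(J,I)$--system, let
$y_0,y_1\in Y$ be distinct, and let $\eta\in J\cap B$. Let
$\dot z_0,\dot z_1$ be canonical $\bbP_{I\cap m(\eta)}$--names for members of
${}^\lambda2$. Then there is a system $\bar q'\geq\bar q$, with trace $p'$,
for which one of the following holds.
\begin{enumerate}
\item[(i)] For some $(\eta,\dot z^*)\in F^{p'}$ we have
$q'_{y_0}\rest\eta\forces\dot z_0=\dot z^*$.
\item[(ii)] There are incomparable $s_0,s_1\in{}^{<\lambda}2$ and
$x_0,x_1\in{}^\lambda2$ such that, for $\ell=0,1$,
\[q'_{y_\ell}\rest\eta\forces s_\ell\vtl\dot z_\ell,\qquad s_\ell\vtl x_\ell,
\qquad(\eta,\check x_\ell)\in F^{p'}.\]
\end{enumerate}
Either alternative remains true in all stronger systems.
\end{lemma}

\begin{proof}
Put $K=m(\eta)$, $\bbP=\bbP_{J\cap K}$ and $\bbQ=\bbP_{I\cap K}$. The set $K$
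is closed and $K\subseteq\eta<\xi$, so the pair $(J\cap K,I\cap K)$ is good
by the inductive hypothesis. For $\zeta\in K$ we have
$J\cap K\cap m(\zeta)=J\cap m(\zeta)$. Therefore $\tr_J$ and $\tr_{J\cap K}$
agree on $\bbQ$, and $\langle q_y\rest K:y\in Y\rangle$ is a
$(J\cap K,I\cap K)$--system with trace $\tr(\bar q)\rest K$. By $(\beta)$, its
members have a common reduction $p\geq\tr(\bar q)\rest K$ in $\bbP$.

Let $G\subseteq\bbP$ be generic with $p\in G$. All $q_y\rest K$ are in
$\bbQ/G$. Work in $\bV[G]$.

\noindent{\sc Case 1:} for some $\alpha<\lambda$, two extensions of
$q_{y_0}\rest K$ in $\bbQ/G$ force in $\bbQ$ different values to
$\dot z_0\rest\alpha$.\\
Choose $r_{y_1}\geq q_{y_1}\rest K$ in $\bbQ/G$ forcing in $\bbQ$ a value
$s_1$ to $\dot z_1\rest\alpha$. Let $r_{y_0}$ be one of the two extensions
whose value $s_0$ is different from $s_1$.

\noindent{\sc Case 2:} otherwise.\\
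The values forced to the $\dot z_0\rest\alpha$ by extensions of
$q_{y_0}\rest K$ in $\bbQ/G$ then cohere. Their union is some $z\in\bV[G]$,
and $q_{y_0}\rest K$ forces in $\bbQ/G$ that $\dot z_0=z$. Let $\dot z^*$ be
a canonical $\bbP$--name for $z$. A generic for $\bbQ/G$ containing
$q_{y_0}\rest K$ interprets $\dot z_0$ and $\dot z^*$ in the same way. So
some $r_{y_0}\geq q_{y_0}\rest K$ in $\bbQ/G$ forces in $\bbQ$ that
$\dot z_0=\dot z^*$. Let $r_{y_1}=q_{y_1}\rest K$.

In both cases put $r_y=q_y\rest K$ for the remaining $y$. Some $p_1\geq p$ in
$G$ forces that $r_{y_0}$ and $r_{y_1}$ are in the quotient. Then $p_1$ is a
reduction of every $r_y$. The objects $p_1$, $r_y$, and $s_0,s_1$ or
$\dot z^*$, belong to $\bV$ and have the stated properties there.

Back in $\bV$, Lemma \ref{sync} gives a $(J\cap K,I\cap K)$--system $\bar r'$
with $r'_y\geq r_y$ and $\tr(\bar r')\geq p_1$. The conditions
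$r'_y\cup q_y$ all have the trace $\tr(\bar r')\cup\tr(\bar q)$. By
\ref{basic}(3), applied in $\bbP_I$ and in $\bbP_J$, they form a
$(J,I)$--system stronger than $\bar q$.

To get $\bar q'$, add the same new promises to all members of this system. In
Case 1 add $(\eta,\check x_0)$ and $(\eta,\check x_1)$, where $x_\ell$ is any
branch through $s_\ell$. In Case 2 add $(\eta,\dot z^*)$. These promises go
into the trace, and the members and the trace are extended purely. Since
$r'_y\leq_\pr q'_y\rest\eta$ and $\bbQ\lessdot\bbP_{I\cap\eta}$, we get (ii)
in Case 1 and (i) in Case 2. The last sentence of the lemma follows from
\ref{basic}(1).
\end{proof}

\begin{theorem}
\label{main}
Let $J\subseteq I$ be admissible. Then $(J,I)$ is good. Moreover, for every
$(J,I)$--system $\bar q=\langle q_y:y\in Y\rangle$ there are
$p^*\geq\tr(\bar q)$ in $\bbP_J$ and $\delta<\lambda$ such that
\begin{enumerate}
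\item[$(\boxdot)$] for all $y\in Y$ and all $r\geq p^*$ in $\bbP_J$ there is
$u\in\bbP_I$ with
\[q_y\leq u,\qquad r\leq_\pr u,\qquad
\dom(c^u)\subseteq(J\times\lambda)\cup(I\times\delta).\]
\end{enumerate}
\end{theorem}

\begin{proof}
By induction on $\alpha<\mu$ we choose $(J,I)$--systems
\[\bar q^\alpha=\langle q^\alpha_{y,\sigma}:y\in Y,\
\sigma\in{}^\alpha2\rangle,\]
with traces $p^\alpha$, so that the following demands hold.
\begin{enumerate}
\item[$(*)_1$] $q^0_{y,\langle\rangle}=q_y$. If $\beta<\alpha$ and
$\sigma\in{}^\alpha2$, then
$q^\beta_{y,\sigma\rest\beta}\leq q^\alpha_{y,\sigma}$ and
$p^\beta\leq p^\alpha$.
\item[$(*)_2$] Suppose that $y\in Y$, that $\sigma_0,\sigma_1\in{}^\alpha2$
are distinct, that $\eta\in J\cap B$, and that $(\eta,\dot z_\ell)$ is a
promise of $q^\alpha_{y,\sigma_\ell}$ for $\ell=0,1$. Then for all
$i_0,i_1<2$, one of the alternatives of Lemma \ref{step} holds in
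$\bar q^{\alpha+1}$ for $\dot z_0,\dot z_1$ and the indices
$(y,\sigma_0\conc\langle i_0\rangle)$, $(y,\sigma_1\conc\langle i_1\rangle)$.
\end{enumerate}
The index sets have size less than $\lambda$ by the choice of $\mu$. At a
limit $\alpha$ let
$q^\alpha_{y,\sigma}=\bigcup_{\beta<\alpha}q^\beta_{y,\sigma\rest\beta}$.
Given $\bar q^\alpha$, there are fewer than $\lambda$ tuples
$(y,\sigma_0,\sigma_1,\eta,\dot z_0,\dot z_1)$ as in $(*)_2$. Apply Lemma
\ref{step} to them one after another, taking unions at limits. This gives a
system $\bar q^+\geq\bar q^\alpha$, and we put
$q^{\alpha+1}_{y,\sigma\conc\langle i\rangle}=q^+_{y,\sigma}$ for $i<2$.

Now let
\[p^*=\bigcup_{\alpha<\mu}p^\alpha\qquad\mbox{and}\qquad
q_{y,b}=\bigcup_{\alpha<\mu}q^\alpha_{y,b\rest\alpha}\quad\mbox{for }
y\in Y,\ b\in{}^\mu2.\]
Then $q_y\leq q_{y,b}$ and $\tr_J(q_{y,b})=p^*$. Altogether there are fewer
than $\lambda$ conditions $q^\alpha_{y,\sigma}$. So there is $\delta<\lambda$
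such that $\dom(c^{q_{y,b}})\subseteq I\times\delta$ for all $y$ and $b$.

To check $(\boxdot)$, fix $y\in Y$ and $r\geq p^*$ in $\bbP_J$, and write
$q_b$ for $q_{y,b}$. Call a promise $(\eta,\dot z)$ of $q_b$ {\em absorbed\/}
if $q_b\rest\eta\forces\dot z=\dot z^*$ for some
$(\eta,\dot z^*)\in F^{p^*}$. If $\eta\in J\cap D$, then
$J\cap m(\eta)=m(\eta)=I\cap m(\eta)$. So every promise of $q_b$ at such an
$\eta$ belongs to $F^{p^*}$ and is absorbed.

For $(\eta,s)\in a^r\setminus a^{p^*}$, say that $b\in{}^\mu2$ is {\em
spoiled by\/} $(\eta,s)$ if $q_b$ has a promise $(\eta,\dot z)$ which is not
absorbed and such that $q_b\rest\eta$ does not force ``$\dot z$ does not
forbid $s$''. This can happen only for $\eta\in J\cap B$.

\begin{claim}
\label{one}
Each $(\eta,s)\in a^r\setminus a^{p^*}$ spoils at most one $b$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that it spoils $b_0\neq b_1$, with witnesses $\dot z_0,\dot z_1$.
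Take $\alpha<\mu$ so large that $b_0\rest\alpha\neq b_1\rest\alpha$ and
$(\eta,\dot z_\ell)$ is a promise of $q^\alpha_{y,b_\ell\rest\alpha}$ for
$\ell=0,1$. Apply $(*)_2$. Alternative (i) would make $(\eta,\dot z_0)$
absorbed, so (ii) holds, with some $s_0,s_1,x_0,x_1$.

Let $\ell<2$. The condition $q_{b_\ell}\rest\eta$ forces
$s_\ell\vtl\dot z_\ell$, and some extension of it forces $s\vtl\dot z_\ell$.
So $s$ and $s_\ell$ are comparable. Also $(\eta,\check x_\ell)\in F^{p^*}$
and $p^*\leq r$, so $s$ is not an initial segment of $x_\ell$. Hence
$s_\ell\vtl s$. As this holds for both values of $\ell$, the sequences $s_0$
and $s_1$ are comparable, a contradiction.
\end{proof}

Since $|a^r|<\lambda=2^\mu$, we may fix $b\in{}^\mu2$ that is not spoiled by
any member of $a^r\setminus a^{p^*}$. Put $u=r\cup q_b$. Because
$\tr_J(q_b)=p^*\subseteq r$, we have $u\in\bbP_I$, and the stems of $u$ and
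$r$ agree on $J$. So $r\leq_\pr u$. The domain of $c^u$ is as required.

We prove $q_b\rest\zeta\leq u\rest\zeta$ by induction on $\zeta\leq\xi$. Let
$\eta<\zeta$, $(\eta,\dot z)\in F^{q_b}$ and
$(\eta,s)\in a^u\setminus a^{q_b}$. Then $(\eta,s)\in a^r\setminus a^{p^*}$.
The condition $u\rest\eta$ extends $r\rest\eta$, and it extends
$q_b\rest\eta$ by the inductive hypothesis. There are two possibilities.
\begin{itemize}
\item The promise is absorbed, with witness $\dot z^*$. Then $q_b\rest\eta$
forces $\dot z=\dot z^*$. Since $p^*\leq r$, the condition $r\rest\eta$
forces that $\dot z^*$ does not forbid $s$ (in $\bbP_{J\cap\eta}$, hence in
$\bbP_{I\cap\eta}$).
\item The promise is not absorbed. Then $q_b\rest\eta$ forces that $\dot z$
does not forbid $s$, by the choice of $b$.
\end{itemize}
In both cases $u\rest\eta$ forces that $\dot z$ does not forbid $s$. Thus
$q_y\leq q_b\leq u$. This proves $(\boxdot)$, and with it clause $(\beta)$ of
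\ref{systems}(3).

For clause $(\gamma)$, let $p^*\geq\tr_J(q)$ be any reduction of
$q\in\bbP_I$, and let $p\in\bbP_J$, $p\leq q$. Then
$p\subseteq\tr_J(q)\subseteq p^*$. Let $(\eta,\dot z)\in F^p$ and
$(\eta,s)\in a^{p^*}\setminus a^p$. We must show that $p^*\rest\eta$ forces
that $\dot z$ does not forbid $s$. If $(\eta,s)\notin a^q$, this follows from
$\tr_J(q)\leq p^*$. If $(\eta,s)\in a^q$, then $q\rest\eta$ forces it.
Suppose that some $r\geq p^*\rest\eta$ in $\bbP_{J\cap\eta}$ forces the
opposite. By \ref{basic}(3), $r\cup p^*\geq p^*$, so $r\cup p^*$ and $q$ have
a common extension. Its restriction to $\eta$ extends both $r$ and
$q\rest\eta$, which is impossible by $(\circledast)$. So $p\leq p^*$.

Finally, by $(\beta)$ every $q\in\bbP_I$ has a reduction above $\tr_J(q)$. If
$q$ extends two members of $\bbP_J$, then by $(\gamma)$ so does this
reduction. This gives $(\alpha)$, and the induction on $\xi$ is complete.
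\end{proof}

\section{The models}
We first describe the extension by $\bbP_\gamma$ for an arbitrary memory
scheme, and then choose a particular one. By \ref{basic}, $\bbP_\gamma$
preserves cofinalities and adds no sequences of ordinals of length less than
$\lambda$. In particular, it preserves $\lambda^{<\lambda}=\lambda$.

\begin{lemma}
\label{support}
Let $I$ be admissible.
\begin{enumerate}
\item For each $q\in\bbP_I$ there is $w\subseteq I$ with $|w|\leq\lambda$
such that $q\in\bbP_J$ whenever $J$ is admissible and
$w\subseteq J\subseteq I$.
\item The same holds for canonical $\bbP_I$--names.
\item $|\bbP_I|\leq(|\gamma|+\lambda)^\lambda$, and there are at most
$(|\gamma|+\lambda)^\lambda$ canonical $\bbP_I$--names.
\end{enumerate}
\end{lemma}

\begin{proof}
Use induction on the least ordinal including $I$. For (1), let $w$ consist of
the coordinates used by $q$ and of the sets $w_{\dot z}\subseteq I\cap
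m(\eta)$ given by (2) for the promises $(\eta,\dot z)$ of $q$. If $J$ is as
stated, then $J\cap m(\eta)$ is admissible and includes $w_{\dot z}$. So
$\dot z$ is a canonical $\bbP_{J\cap m(\eta)}$--name.

For (2), a canonical name mentions at most $\lambda$ conditions, by the chain
condition. Take the union of their sets $w$. A maximal antichain of $\bbP_I$
included in $\bbP_J$ is a maximal antichain of $\bbP_J$, as
$\bbP_J\lessdot\bbP_I$. Clause (3) follows by counting, again using the chain
condition.
\end{proof}

Let $G\subseteq\bbP_\gamma$ be generic, and put $\bV_J=\bV[G\cap\bbP_J]$ for
admissible $J$. For $\eta<\gamma$ define $c_\eta\in{}^\lambda\lambda$ by
$c_\eta(\alpha)=c^p(\eta,\alpha)$ for suitable $p\in G$. Let
$c'_\eta\in{}^\lambda2$ be $c_\eta$ modulo $2$, and let
\[A_\eta=\{s\in X_\eta:(\eta,s)\in a^p\mbox{ for some }p\in G\}.\]

\begin{proposition}
\label{generics}
The following hold in $\bV[G]$.
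\begin{enumerate}
\item If $\eta\in D$, then one function dominates all members of
${}^\lambda\lambda\cap\bV_{m(\eta)}$.
\item If $\eta\in B$, then ${}^\lambda2\cap\bV_{m(\eta)}$ is meagre.
\item Let $J$ be admissible and $\eta\notin J$. Let
$\langle e_\delta:\delta<\lambda\rangle\in\bV_J$, where $e_\delta$ is a
partial function from $\lambda\setminus\delta$ to $\lambda$ of size less than
$\lambda$. Then $e_\delta\subseteq c_\eta$ for unboundedly many $\delta$. In
particular, no member of $\bV_J$ dominates $c_\eta$.
\item If $J$ is closed and $\eta\notin J$, then $c'_\eta$ belongs to no
meagre set coded in $\bV_J$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1), (2) A promise may be added to any condition. Hence
\begin{enumerate}
\item[$(*)_1$] each $z\in Z_\eta\cap\bV_{m(\eta)}$ forbids fewer than
$\lambda$ members of $A_\eta$.
\end{enumerate}
Next let $E\subseteq X_\eta$ be a ground model set of one of the following
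forms: a column $\{\alpha\}\times\lambda$ if $\eta\in D$, or a set of
$\lambda$ pairwise incomparable extensions of some $t\in{}^{<\lambda}2$ if
$\eta\in B$. We claim that
\begin{enumerate}
\item[$(*)_2$] $A_\eta\cap E\neq\emptyset$.
\end{enumerate}
Any member of $Z_\eta$ forbids fewer than $\lambda$ elements of $E$. So,
given $p$, there are $r\geq p\rest\eta$ in $\bbP_\eta$ and $s\in E$ such that
$r$ forces that no promise of $p$ at $\eta$ forbids $s$. Adding $(\eta,s)$ to
the stem of $r\cup p$ gives an extension of $p$. This proves $(*)_2$.

If $\eta\in D$, then the function
$\alpha\mapsto\min\{\beta:(\alpha,\beta)\in A_\eta\}$ is total by $(*)_2$,
and it is as required by $(*)_1$. If $\eta\in B$, then by $(*)_2$ each of the
open sets
\[\bigcup\{[s]:s\in A_\eta,\ \lh(s)\geq\alpha\}\qquad(\alpha<\lambda)\]
is dense. By $(*)_1$ their intersection is disjoint from $\bV_{m(\eta)}$.

(3) Fix a $\bbP_J$--name for the sequence, forced by every condition to be of
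the stated form. Let $q\in\bbP_\gamma$. Apply Theorem \ref{main} to the
$(J,\gamma)$--system whose only member is $q$, and get $p^*$ and $\delta$.
Clause $(\boxdot)$ stays true if $\delta$ is increased, so $\delta$ can be
taken above any given ordinal less than $\lambda$. Choose $r\geq p^*$ in
$\bbP_J$ deciding $e_\delta$, and let $u$ be given by $(\boxdot)$. Then $c^u$
is undefined on $\{\eta\}\times(\lambda\setminus\delta)$. So $u$ has a pure
extension forcing $e_\delta\subseteq c_\eta$. For the last assertion, given
$h\in{}^\lambda\lambda\cap\bV_J$, take
$e_\delta=\{(\delta,h(\delta)+1)\}$.

(4) Let $\dot O$ be a $\bbP_J$--name for a dense subset of
${}^{<\lambda}2$, and let $q\in\bbP_\gamma$. We may assume that
$c^q(\eta,\cdot)$ is a sequence; let $s$ be its parity. Choose
$r\geq q\rest J$ in $\bbP_J$ and $t$ extending $s$ such that
$r\forces t\in\dot O$. By \ref{basic}(3), $r\cup q$ extends $r$ and $q$, and
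its first component agrees with $c^q$ at $\eta$. So it has an extension
forcing $t\vtl c'_\eta$.
\end{proof}

\begin{theorem}
\label{hechler}
Assume that $\lambda=\lambda^{<\lambda}$ is uncountable and not strongly
inaccessible. Let $S$ and $R$ be directed partial orders with no greatest
element, such that $S$ is well founded and $\gb(S),\gb(R)>\lambda$. Then some
$({<}\lambda)$--complete $\lambda^+$--cc forcing notion forces
\[\begin{array}{ll}
\non(\cM)=\gb(S),&\quad\gb_\lambda=\min\{\gb(S),\gb(R)\},\\[2pt]
\cov(\cM)=\gd(S),&\quad\gd_\lambda=\max\{\gd(S),\gd(R)\},
\end{array}\]
and $2^\lambda=(|S|\cdot|R|)^\lambda$. The right-hand sides are computed in
$\bV$.
\end{theorem}

\begin{proof}
Add a greatest element $\infty$ to $R$. The coordinates will be the members
of $S\times(R\cup\{\infty\})$, with $D=S\times R$ and
$B=S\times\{\infty\}$. Put
\[m(y,x)=\{(y',x'):y'<y,\mbox{ and either }x'\leq x\mbox{ or }x'=\infty\}.\]
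Since $S$ is well founded, the coordinates can be well ordered so that
$(y',x')$ precedes $(y,x)$ whenever $y'<y$. We identify them with the
elements of an ordinal $\gamma$ in this way. Each $m(y,x)$ is admissible and
each $m(y,\infty)$ is closed, so we have a memory scheme. The sets $m(y,x)$
increase with $y$ and $x$.

Force with $\bbP_\gamma$. The value of $2^\lambda$ follows from
\ref{support}(3), as the functions $c_\eta$ are distinct. Every set of at
most $\lambda$ coordinates is included in $m(\eta)$ for some $\eta\in D$.
Hence, by Lemma \ref{support},
\begin{enumerate}
\item[$(*)_1$] every member of ${}^\lambda\lambda$ in $\bV[G]$ belongs to
$\bV_{m(\eta)}$ for some $\eta\in D$, and so to $\bV_{m(y,\infty)}$ for some
$y\in S$.
\end{enumerate}
Every meagre set is included in one coded by $\lambda$ dense subsets of
${}^{<\lambda}2$, and $(*)_1$ applies to such codes too. By the chain
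condition,
\begin{enumerate}
\item[$(*)_2$] in $\bV[G]$, every subset of $S$ of size less than $\gb(S)$ is
bounded, and no subset of size less than $\gd(S)$ is cofinal; the same holds
for the product order $D=S\times R$.
\end{enumerate}
Note that $\gb(D)=\min\{\gb(S),\gb(R)\}$ and
$\gd(D)=\max\{\gd(S),\gd(R)\}$.

By $(*)_1$ and $(*)_2$, any fewer than $\gb(D)$ functions lie in one model
$\bV_{m(\eta)}$ with $\eta\in D$. So they are bounded, by \ref{generics}(1).
The functions given by \ref{generics}(1), for $\eta$ in a cofinal subset of
$D$, form a dominating family. Thus $\gb_\lambda\geq\gb(D)$ and
$\gd_\lambda\leq\gd(D)$.

For the opposite inequalities, assign to each $h\in{}^\lambda\lambda$ some
$\eta_h\in D$ with $h\in\bV_{m(\eta_h)}$. If $\eta\in D$ and
$\eta\not\leq\eta_h$ in the product order, then $\eta\notin m(\eta_h)$. So
$h$ does not dominate $c_\eta$, by \ref{generics}(3). Therefore
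$\{c_\eta:\eta\in E\}$ is unbounded whenever $E\subseteq D$ is unbounded,
which gives $\gb_\lambda\leq\gb(D)$. Also, if $\mathcal F$ is a dominating
family, then $\{\eta_h:h\in\mathcal F\}$ is cofinal in $D$, which gives
$\gd_\lambda\geq\gd(D)$.

The argument for the meagre ideal is parallel. By \ref{generics}(2), the sets
${}^\lambda2\cap\bV_{m(y,\infty)}$ are meagre. Each set of size less than
$\gb(S)$ is included in one of them, and those with $y$ in a cofinal subset
of $S$ cover ${}^\lambda2$. So $\non(\cM)\geq\gb(S)$ and
$\cov(\cM)\leq\gd(S)$. Next, assign to each meagre set $M$ some $y_M\in S$
such that $M$ is included in a meagre set coded in $\bV_{m(y_M,\infty)}$. By
\ref{generics}(4), $c'_{(y,\infty)}\notin M$ whenever $y\not\leq y_M$. Hence
$\{c'_{(y,\infty)}:y\in E\}$ is not meagre for any unbounded $E\subseteq S$.
Also, for any covering of ${}^\lambda2$ by meagre sets $M$, the points $y_M$
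are cofinal in $S$. So $\non(\cM)\leq\gb(S)$ and $\cov(\cM)\geq\gd(S)$.
\end{proof}

\begin{conclusion}
\label{values}
Assume that $\lambda=\lambda^{<\lambda}$ is uncountable and not strongly
inaccessible. Let $\lambda<\theta_1\leq\theta_2\leq\theta_3\leq\theta_4$ be
regular cardinals, and let $\theta_4\leq\theta_5=\theta_5^\lambda$. Then some
$({<}\lambda)$--complete $\lambda^+$--cc forcing notion forces
\[\begin{array}{c}
\add(\cM)=\gb_\lambda=\theta_1,\qquad\non(\cM)=\theta_2,\qquad
\cov(\cM)=\theta_3,\\[2pt]
\gd_\lambda=\cof(\cM)=\theta_4,\qquad2^\lambda=\theta_5.
\end{array}\]
\end{conclusion}

\begin{proof}
Apply Theorem \ref{hechler} to the product orders
$S=\theta_2\times\theta_3$ and
$R=\theta_1\times\theta_4\times(\theta_5+1)$, and use \eqref{truss}.
\end{proof}

\begin{remark}
Following \cite{BHZ}, a set is {\em combinatorially meagre\/} if it is
included in
\[\{z\in{}^\lambda2:z\rest L_\alpha\neq x\rest L_\alpha
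\mbox{ for all large }\alpha\}\]
for some $x\in{}^\lambda2$ and some partition
$\langle L_\alpha:\alpha<\lambda\rangle$ of $\lambda$ into bounded intervals.
Let $\cM^{\rm comb}$ be the ideal of these sets. It is asked in
\cite[Question 2.3]{vdV25} whether $\non(\cM^{\rm comb})<\non(\cM)$ or
$\cov(\cM)<\cov(\cM^{\rm comb})$ is consistent. Both are, simultaneously.
Indeed, apply \ref{generics}(3) with $e_\delta=x\rest L_\alpha$ for an
interval $L_\alpha$ above $\delta$. It shows that $c'_\eta$ avoids every such
set coded in $\bV_J$, for admissible $J\not\ni\eta$. So the proof of Theorem
\ref{hechler} gives $\non(\cM^{\rm comb})\leq\theta_1$ and
$\cov(\cM^{\rm comb})\geq\theta_4$ in the model of \ref{values}.
\end{remark}

\section{Can the other two inequalities be strict?}
In all the models above, $\add(\cM)=\gb_\lambda$ and
$\cof(\cM)=\gd_\lambda$. We show that this is unavoidable at successor
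cardinals. In this section $\lambda=\kappa^+=2^\kappa$.

\begin{definition}
\label{rundef}
Let $\Sigma$ be the set of all sequences
$\bar s=\langle s_i:i<\kappa\rangle$ of members of ${}^{<\lambda}2$. Then
$|\Sigma|=\lambda$. Fix an enumeration
$\langle\bar t^{\,\beta}:\beta<\lambda\rangle$ of $\Sigma$ and surjections
$\pi_\beta:\kappa\longrightarrow\beta+1$ for $\beta<\lambda$.
\begin{enumerate}
\item For $h:\Sigma\longrightarrow\lambda$, the {\em run of $h$\/} is the
sequence $\langle\bar s^\alpha:\alpha<\lambda\rangle$ in $\Sigma$ defined as
follows. All $s^0_i$ are empty, and at limits we take unions in each
coordinate. Given $\bar s^\alpha$ and $i<\kappa$, let
$\beta=\pi_{h(\bar s^\alpha)}(i)$. Put $s^{\alpha+1}_i=t^\beta_i$ if
$s^\alpha_i\vtl t^\beta_i$, and
$s^{\alpha+1}_i=s^\alpha_i\conc\langle0\rangle$ otherwise. Let
\[x^h_i=\bigcup_{\alpha<\lambda}s^\alpha_i\in{}^\lambda2\qquad\mbox{and}
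\qquad X(h)=\{x^h_i:i<\kappa\}.\]
\item For a meagre set $M$, fix an increasing sequence
$\langle N_\alpha:\alpha<\lambda\rangle$ of nowhere dense sets covering $M$.
Choose $g_M:\Sigma\longrightarrow\lambda$ so that, if $\beta=g_M(\bar s)$,
then for every $i<\kappa$
\[s_i\vtl t^\beta_i\qquad\mbox{and}\qquad
[t^\beta_i]\cap N_{\lh(s_i)}=\emptyset.\]
\end{enumerate}
\end{definition}

\begin{lemma}
\label{run}
Let $\langle\bar s^\alpha:\alpha<\lambda\rangle$ be the run of $h$. If
$g_M(\bar s^\alpha)\leq h(\bar s^\alpha)$ for unboundedly many $\alpha$, then
$X(h)\not\subseteq M$. In particular, this holds if
$g_M(\bar s)\leq h(\bar s)$ for all but fewer than $\lambda$ members $\bar s$
of $\Sigma$.
\end{lemma}

\begin{proof}
For each such $\alpha$ there is $i<\kappa$ with
$\pi_{h(\bar s^\alpha)}(i)=g_M(\bar s^\alpha)$. One and the same $i$ works
for unboundedly many $\alpha$. For these $\alpha$, the set
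$[s^{\alpha+1}_i]$ is disjoint from $N_{\lh(s^\alpha_i)}$, and
$\lh(s^\alpha_i)\geq\alpha$. So $x^h_i\notin\bigcup_\alpha N_\alpha$. For the
second assertion, note that the $\bar s^\alpha$ are pairwise distinct.
\end{proof}

\begin{theorem}
\label{zfc}
If $\lambda=\lambda^{<\lambda}$ is a successor cardinal, then
$\add(\cM)=\gb_\lambda$ and $\cof(\cM)=\gd_\lambda$.
\end{theorem}

\begin{proof}
Identify $\Sigma$ with $\lambda$. If $\mathcal F$ is a dominating family,
then $\bigcup_{h\in\mathcal F}X(h)$ is not meagre, by Lemma \ref{run}. Hence
$\non(\cM)\leq\gd_\lambda$, and $\cof(\cM)=\gd_\lambda$ by \eqref{truss}.

Suppose that $\theta=\add(\cM)<\gb_\lambda$. By \eqref{truss},
$\cov(\cM)=\theta$. So ${}^\lambda2$ is the union of an increasing sequence
$\langle M_\zeta:\zeta<\theta\rangle$ of meagre sets. Let $h$ dominate all
the $g_{M_\zeta}$. By Lemma \ref{run}, no $M_\zeta$ includes $X(h)$. This is
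impossible, because $\theta$ is regular and $|X(h)|\leq\kappa<\theta$.
\end{proof}

Khomskii, Koelbing, Laguzzi and Wohofsky \cite{KKLW} proved that a
$({<}\lambda)$--distributive tree forcing adds a Cohen $\lambda$--real if it
adds a dominating function which is the image of the generic under a ground
model continuous map. For successor $\lambda$, the assumptions about trees
and continuity can be dropped.

\begin{corollary}
Let $\lambda=\lambda^{<\lambda}$ be a successor cardinal. Every
$({<}\lambda)$--distributive forcing notion that adds a function dominating
${}^\lambda\lambda\cap\bV$ adds a Cohen $\lambda$--real over $\bV$.
\end{corollary}

\begin{proof}
The set $\Sigma$ does not change in the extension. Use the enumeration and
the surjections from $\bV$, and let $h$ dominate all ground model functions
from $\Sigma$ to $\lambda$. Suppose that each $x^h_i$ lies in a closed
nowhere dense set coded in $\bV$. By distributivity the sequence of these
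$\kappa$ codes is in $\bV$. So $X(h)$ is included in one closed nowhere dense
set $M$ coded in $\bV$. We can choose $g_M$ in $\bV$, and this contradicts
Lemma \ref{run}.
\end{proof}

Lemma \ref{run} also shows what the forcing of Section 3 has to destroy.
Suppose that the possible positions at stage $\delta$ can be listed in
advance in a small set $Y_\delta$, as with the indexing sequences of
\cite{RoSh942}. Then an unbounded family does the work of a dominating one.

\begin{proposition}
If $\lambda$ is a successor cardinal and $\diamondsuit^*_\lambda$ holds, then
$\non(\cM)=\gb_\lambda$.
\end{proposition}

\begin{proof}
Note that $\diamondsuit^*_\lambda$ implies $\lambda^{<\lambda}=\lambda$. By
the usual coding, it gives sets $Y_\delta\subseteq\Sigma$ of size at most
$\kappa$ with the following property: for any
$\langle x_i:i<\kappa\rangle$ in ${}^\lambda2$, we have
$\langle x_i\rest\delta:i<\kappa\rangle\in Y_\delta$ for club many $\delta$.
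By \cite{CuSh95}, the bounding number modulo the club filter equals
$\gb_\lambda$. That is, there is $\mathcal F\subseteq{}^\lambda\lambda$ of
size $\gb_\lambda$ such that every member of ${}^\lambda\lambda$ is exceeded
on a stationary set by some member of $\mathcal F$. For $f\in\mathcal F$ put
$h_f(\bar s)=f(\lh(s_0))$.

Given a meagre set $M$, choose $f\in\mathcal F$ such that
$f(\delta)>\sup g_M[Y_\delta]$ for stationarily many $\delta$. Consider the
run of $h_f$. For club many $\delta$, all $s^\delta_i$ have length $\delta$
and $\bar s^\delta\in Y_\delta$. So
$g_M(\bar s^\delta)\leq h_f(\bar s^\delta)$ for stationarily many $\delta$,
and $X(h_f)\not\subseteq M$ by Lemma \ref{run}. Thus
$\bigcup_{f\in\mathcal F}X(h_f)$ is a non-meagre set of size at most
$\gb_\lambda$.
\end{proof}

By Conclusion \ref{values} and Theorem \ref{zfc}, we now know exactly which
assignments of regular values with $\non(\cM)\leq\cov(\cM)$ are possible for
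the six characteristics at a successor $\lambda=\lambda^{<\lambda}$. Our
method says nothing about the opposite order of these two numbers.

\begin{problem}
Is $\cov(\cM)<\non(\cM)$ consistent for a successor cardinal
$\lambda=\lambda^{<\lambda}$?
\end{problem}

\end{document}
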